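\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Magnetic confinement without symmetry]{Magnetic confinement for the 3D relativistic Vlasov-Maxwell system without symmetry}
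\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vlasov-Maxwell system, magnetic confinement, stellarator, guiding-center limit.}
\subjclass[2020]{Primary 35Q83, 35Q61, 82D10.}

\begin{abstract}
In a fusion device, a magnetic field has to keep the plasma off the wall. We prove that this can be done for the three-dimensional relativistic Vlasov-Maxwell system in a bounded, perfectly conducting vessel. The data may have any size, there may be several species, and no symmetry is assumed for the vessel, the field or the data. The external field needs only one closed magnetic surface around the plasma, so both tokamaks and stellarators are covered. For gyrotropic data and any finite time, every sufficiently strong static field yields a classical solution in which no particle crosses this surface. For arbitrary smooth data, a field of the same shape with a suitable time-dependent amplitude, finite on finite time intervals, yields a global classical solution that is confined for all time. We also prove that the guiding-center Vlasov-Maxwell system is globally well-posed for large data and that it is the strong-field limit, for gyrotropic data, on every finite time interval.
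\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This paper concerns a collisionless plasma in a bounded three-dimensional vessel. We ask whether a finite external magnetic field can keep every particle away from the wall when the plasma is large, has no symmetry, and interacts through the full Maxwell equations.

In the whole space, the Cauchy problem for the relativistic Vlasov-Maxwell system has a long history. Global weak solutions are due to DiPerna-Lions \cite{DL}. Glassey-Strauss \cite{GS} showed that a classical solution continues as long as its momentum support is bounded; see \cite{KS,Pa,LS} for other proofs and criteria. Large global classical solutions were obtained by Glassey-Schaeffer \cite{GSc} under a translation symmetry and by Wang \cite{Wa} under a cylindrical symmetry. A recent preprint of OpenAI \cite{OAI} removes all symmetry for one species in $\R^3$. These theorems involve no wall and do not address confinement. In a domain with boundary, weak solutions exist \cite{Guo1}, but particles that reach the wall can create singularities \cite{Guo2}.

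For the Vlasov-Poisson system, confinement has been proved in several geometries; see for instance \cite{CCM}. For the Vlasov-Maxwell system, confined steady states are constructed in \cite{We}. The dynamical problem was solved by Nguyen-Nguyen-Strauss \cite{NNS} in a slab, with a field that is infinite at the wall. It was then solved by Jang-Strain-Wong \cite{JSW} for axisymmetric solutions in a planar annulus, with a time-dependent field that is finite on finite time intervals. Both problems have a single space variable, and both proofs control the position of a particle through the canonical momentum that comes with the symmetry. The three-dimensional problem for tokamaks and stellarators is the goal stated in \cite{JSW}.

Without symmetry that canonical momentum is lost. What remains is the tendency of a particle to follow the field lines when the strength $\lambda$ of the field is large. This is well understood when the fields are prescribed \cite{Bo2,FR}; for self-consistent limits in other regimes see \cite{GSR,Bo1}. The closest result to ours is that of Cheverry-Ibrahim \cite{CI}, which follows work on cold and on dilute plasmas \cite{CI0,CIP}. In the whole space, they obtain a positive lifespan independent of $\lambda$ for dense, hot plasmas that are close in $L^2$ to a well-prepared approximate solution. For confinement we need to reach an arbitrary time, and we need to know where each particle is. We are not aware of an earlier confinement theorem for the Vlasov-Maxwell dynamics with large data and no symmetry.

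The main difficulty is that the confining field makes the particles radiate. Their acceleration has size $\lambda$, so the representation formula for the self-consistent field contains a factor $\lambda$. The energy method shows that the solution is within $O(1/\lambda)$ of its formal limit in $L^2$. These two factors cancel, and they leave an error of order one in the impulse received by a single particle. This is not enough to close the estimates on a long time interval.

We show that this error in fact tends to zero. Frequencies much smaller than $\lambda$ are controlled by the energy estimate. At frequencies much larger than $\lambda$, light does not resonate with the particles. At frequencies comparable to $\lambda$ there are true cyclotron resonances. However, the relativistic gyrofrequency depends on the energy, so each wave resonates only with a null set of momenta, and this gives the required gain. All these estimates are made at the $H^1$ level for the fields, which is preserved by reflection at a conducting wall of any shape.

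Two further steps complete the proof. First, the limit system has global large solutions, because the magnetic moment bounds two components of the momentum. Second, a short magnetic pulse turns any distribution into one that is weakly close to its gyroaverage, and confinement is stable under such weak perturbations.

\subsection{The relativistic Vlasov-Maxwell system}
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outer normal $\nu$. We consider finitely many species $\alpha$, with charges $e_\alpha\ne0$ and masses $m_\alpha>0$, and we put $q_\alpha=e_\alpha/m_\alpha$. The speed of light is $1$, the variable $p\in\R^3$ is the momentum per unit mass, and
\[
\gamma=\sqrt{1+|p|^2},\qquad v=p/\gamma .
\]
The distributions $f_\alpha(t,x,p)$ and the self-consistent field $F=(E,B)$ satisfy
\begin{equation}\label{Vlasov}
\partial_tf_\alpha+v\cdot\nabla_xf_\alpha+q_\alpha\big(E+v\times(B+B_{ext})\big)\cdot\nabla_pf_\alpha=0,
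\end{equation}
\begin{equation}\label{Maxwell}
\partial_tE=\curl B-j,\quad \partial_tB=-\curl E,\quad \dv E=\rho,\quad \dv B=0,
\end{equation}
where $\rho=\rho[f]=\sum_\alpha e_\alpha\int f_\alpha\,dp$ and $j=j[f]=\sum_\alpha e_\alpha\int vf_\alpha\,dp$. From now on we omit the index $\alpha$. Statements about $f$ apply to each species, and norms are summed over the species.

\subsection{Initial and boundary conditions}
The wall is a perfect conductor:
\begin{equation}\label{boundary}
E\times\nu=0,\qquad B\cdot\nu=0\qquad\text{on }\partial\Omega .
\end{equation}
No boundary condition is needed for $f$, since no particle will reach the wall. The operator $M(E,B)=(\curl B,-\curl E)$, with domain $H_0(\curl)\times H(\curl)$, is skew-adjoint on $L^2(\Omega)^6$ \cite[Chapter VII]{DuL}. We write
\[
\|F\|_{(k)}=\sum_{i=0}^k\|M^iF\|_{L^2(\Omega)},\qquad \cE_k=\|f\|_{H^k(\R^6)}+\|F\|_{(k)} .
\]
Let $U$ be an open set with $\overline U\subset\Omega$. It is the region in which the plasma is to be kept.

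\begin{definition}
A datum $(f^0,F^0)$ is \emph{admissible} if $0\le f^0\in C_c^\infty(U\times\R^3)$, and if $F^0\in C^\infty(\overline\Omega)$ satisfies $\dv E^0=\rho[f^0]$, $\dv B^0=0$ and \eqref{boundary} and belongs to the domain of every power of $M$. A family $\cD$ of admissible data is \emph{bounded} if all the $f^0$ are supported in one compact subset of $U\times\R^3$ and each $\cE_k$ is bounded on $\cD$.

A \emph{solution} is a $C^\infty$ solution of the equations that is admissible at each time, with $f$ supported in a compact subset of $U\times\R^3$ on each compact time interval.
\end{definition}

The condition on the powers of $M$ is the usual compatibility condition for smooth solutions. For any $f^0$ one can take $B^0=0$ and let $E^0$ be the electrostatic field with a grounded wall. One can then add arbitrary divergence-free fields in $C_c^\infty(\Omega)$. A single admissible datum is a bounded family.

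\subsection{A finite external magnetic field}
We use external fields of the form
\begin{equation}\label{Bext}
B_{ext}(t,x)=\lambda(t)\,\cB(x),\qquad \lambda>0 .
\end{equation}

\begin{hypothesis}\label{hyp}
The field $\cB\in C^\infty(\overline\Omega;\R^3)$ satisfies:
\begin{enumerate}
\item $\dv\cB=0$, and $\cB$ does not vanish on $\overline U$;
\item every field line of $\cB$ through a point of $U$ is contained in $U$.
\end{enumerate}
\end{hypothesis}

\begin{remark}
Condition (2) holds if $\partial U$ is a smooth surface to which $\cB$ is tangent, that is, a magnetic surface. Nothing is required of the field lines inside $U$, which may be chaotic. The field may be curl-free.
\end{remark}

\begin{remark}\label{anytorus}
Suppose that $\overline\Omega$ is diffeomorphic to a solid torus, possibly knotted, with coordinates $(s,y_1,y_2)\in\mathbb S^1\times\{|y|\le1\}$. Then $\cB=\nabla y_1\times\nabla y_2$ and $U=\{|y|<r\}$ satisfy Hypothesis \ref{hyp} for every $r\in(0,1)$. Thus every compact subset of every such vessel lies in a suitable $U$.
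\end{remark}

Near $\overline U$ we set
\[
\beta=|\cB|,\qquad b=\cB/\beta,\qquad u=p\cdot b,\qquad w=p-ub,\qquad \mu=|w|^2/\beta .
\]
Let $R_\theta$ be the flow of the vector field $\partial_\theta=(p\times b)\cdot\nabla_p$. It fixes $x$ and rotates $p$ about $b(x)$. The \emph{gyroaverage} of $f$ is
\[
\Pi f=\frac1{2\pi}\int_0^{2\pi}f\circ R_\theta\,d\theta ,
\]
and $f$ is \emph{gyrotropic} if $\Pi f=f$. For example, any function of $(x,|p|)$ is gyrotropic. Note that $\rho[\Pi f]=\rho[f]$, so $(\Pi f^0,F^0)$ is admissible if $(f^0,F^0)$ is.

A gyrotropic function $\bar f$ is a function of $(x,u,\mu)$. In these variables, with $\gamma=(1+u^2+\mu\beta)^{1/2}$, the formal limit of \eqref{Vlasov} as $\lambda\to\infty$ is
\begin{equation}\label{GC}
\partial_t\bar f+\frac u\gamma\,b\cdot\nabla_x\bar f+\Big(q\bar E\cdot b-\frac{\mu}{2\gamma}\,b\cdot\nabla\beta\Big)\partial_u\bar f=0 .
\end{equation}
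We call \eqref{GC}, coupled to \eqref{Maxwell}--\eqref{boundary} for $\bar F=(\bar E,\bar B)$, the \emph{guiding-center system}.

\subsection{Main results}
We assume Hypothesis \ref{hyp} throughout. The first theorem is a three-dimensional counterpart, without symmetry, of the main theorems of \cite{JSW}.

\begin{theorem}[Global well-posedness and confinement for arbitrary data]\label{thm1}
Let $\cD$ be a bounded family of admissible data. There is a smooth function $\lambda:[0,\infty)\to(0,\infty)$ such that, for every datum in $\cD$, the problem \eqref{Vlasov}--\eqref{Bext} has a unique solution on $[0,\infty)$. It satisfies $\supp_xf(t)\subset U$, and hence
\[
\dist(\supp_xf(t),\partial\Omega)>\dist(U,\partial\Omega)>0\qquad\text{for all }t\ge0 .
\]
The function $\lambda$ can be chosen to vary only during a sequence of pulses, which have arbitrarily small total duration and are separated by intervals of any prescribed length $T$.
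\end{theorem}

The second theorem shows that for gyrotropic data the field need not vary at all on a given time interval.

\begin{theorem}[Confinement by a static field]\label{thm2}
Let $\cD$ be a bounded family of admissible data, and let $T>0$ and $C_0\ge0$. There are $\lambda_0$ and a compact set $S\subset U\times\R^3$ with the following property. For every constant $\lambda\ge\lambda_0$ and every datum in $\cD$ such that
\begin{equation}\label{prepared}
\|f^0-\Pi f^0\|_{L^2}\le C_0/\lambda,
\end{equation}
the problem \eqref{Vlasov}--\eqref{Bext} has a unique solution on $[0,T]$, and $\supp f(t)\subset S$ for $0\le t\le T$.
\end{theorem}

The third theorem describes the confined plasma.

\begin{theorem}[The guiding-center limit]\label{thm3}
\leavevmode
\begin{enumerate}
\item For every gyrotropic admissible datum, the guiding-center system has a unique solution on $[0,\infty)$.
\item In Theorem \ref{thm2}, let $(\bar f,\bar F)$ be the guiding-center solution with datum $(\Pi f^0,F^0)$. Then
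\[
\sup_{0\le t\le T}\big(\|f-\bar f\|_{L^2}+\|F-\bar F\|_{L^2}\big)\le C/\lambda ,
\]
with $C$ depending only on $\cD$, $T$ and $C_0$. Along the characteristics issued from $\supp f^0$, the difference between $(x,u,\mu)$ and its value on the corresponding characteristic of \eqref{GC} tends to zero uniformly on $[0,T]$ as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
As in \cite{JSW}, the time-dependent field of Theorem \ref{thm1} is a prescribed control. The electric field that its variation would induce is not part of the model, and $\lambda(t)$ may be unbounded as $t\to\infty$. The field of Theorem \ref{thm2} is static, so it induces no electric field. We do not prove that $\lambda_0$ can be chosen independently of $T$, or that \eqref{prepared} can be dropped for a static field.
\end{remark}

\subsection{Organization of the paper}
Sections \ref{sec:fields}--\ref{sec:derivatives} contain a priori estimates. In Section \ref{sec:fields} we represent the self-consistent fields and estimate their integrals along trajectories. In Section \ref{sec:confinement} we use these estimates to locate every particle. In Section \ref{sec:momentum} we bound the momentum support for the guiding-center system. In Section \ref{sec:derivatives} we show, for both systems, that a bound on the support controls all derivatives. In Section \ref{sec:global} we construct the solutions and the function $\lambda(t)$ and prove the theorems.

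\section{A priori estimates for the self-consistent fields}\label{sec:fields}

All constants may depend on $\Omega$, $U$, $\cB$ and the species. Put $U_s=\{x:\dist(x,U)<s\}$. Fix $\delta\in(0,1)$ so small that $\overline{U_{4\delta}}\subset\Omega$ and
\begin{equation}\label{delta}
\cB\neq0\quad\text{and}\quad\delta|\nabla b|\le\tfrac12\qquad\text{on }\overline{U_{4\delta}} .
\end{equation}
We write $z=(x,p)$ and $Q_P=\overline U\times\{|p|\le P\}$. We fix $\Theta\in C_c^\infty(\{|\xi|<2\})$ with $0\le\Theta\le1$ and $\Theta=1$ for $|\xi|\le1$, and $\chi_1\in C_c^\infty(U_\delta)$ with $0\le\chi_1\le1$ and $\chi_1=1$ near $\overline U$. For open sets $O'\Subset O\subset\Omega$ and $k\ge1$, the interior estimate for the div-curl system reads
\begin{equation}\label{elliptic}
\|F\|_{H^k(O')}\lesssim\|F\|_{(k)}+\|(\dv E,\dv B)\|_{H^{k-1}(O)} .
\end{equation}

\subsection{Representation of the fields}
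We first put the two systems in a common form. Define
\[
K_F=q(E+v\times B),\quad A_F=v\cdot\nabla_x+K_F\cdot\nabla_p,\quad L=q(v\times\cB)\cdot\nabla_p=\frac{q\beta}\gamma\,\partial_\theta .
\]
Then \eqref{Vlasov} is $(\partial_t+A_F+\lambda L)f=0$. The averaged vector field
\[
\bar A_F\varphi=\frac1{2\pi}\int_0^{2\pi}\big(A_F(\varphi\circ R_\theta)\big)\circ R_{-\theta}\,d\theta
\]
is affine in $F(t,x)$, with coefficients smooth in $z$. It commutes with $R_\theta$, and it is divergence-free because $R_\theta$ preserves volume. On gyrotropic functions it equals $\Pi A_F$.

The components of $Y(z)=(x,u,\gamma)$ are gyrotropic. Since $\Pi p=ub$ and $\Pi(p\otimes p)=u^2\,b\otimes b+\frac12|w|^2(I-b\otimes b)$, we find
\begin{equation}\label{GCchar}
\bar A_Fx=\frac u\gamma b,\qquad \bar A_Fu=qE\cdot b+\frac{|w|^2}{2\gamma}\dv b,\qquad \bar A_F\gamma=q\frac u\gamma E\cdot b ,
\end{equation}
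where $|w|^2=\gamma^2-1-u^2$. As $\beta\dv b=-b\cdot\nabla\beta$, it follows that $\bar A_F\mu=0$. Hence \eqref{GC} is the equation $(\partial_t+\bar A_{\bar F})\bar f=0$, which preserves gyrotropy. Both systems therefore consist of \eqref{Maxwell}--\eqref{boundary} and
\begin{equation}\label{general}
\partial_tf+\dv_z(Wf)=0,\qquad \dv_zW=0,\qquad j=\sum_\alpha e_\alpha\int Vf_\alpha\,dp .
\end{equation}
Here $W$ is affine in $F$, and its $x$-component $V$ is $v$ for \eqref{Vlasov} and $(u/\gamma)b$ for \eqref{GC}. In particular $\|f(t)\|_{L^\infty}$ is constant. We write $a=W\cdot\nabla_zV$ for the acceleration.

The following is the formula of Glassey-Strauss \cite{GS}, extended to velocities that depend on $x$.

\begin{lemma}\label{representation}
Let $(f,F)$ solve either system on $[t_0,t_1]$, with $t_1\le t_0+\delta$. For $x\in U_\delta$ put $r=|x-y|$, $n=(x-y)/r$ and $D=1-n\cdot V$. Then
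\begin{equation}\label{rep}
F(t,x)=F^{in}(t,x)+\sum_\alpha\frac{e_\alpha}{4\pi}\int_{r\le t-t_0}\int(\kappa,n\times\kappa)f_\alpha\,dp\,dy,
\end{equation}
\[
\kappa=\frac{(1-|V|^2)(n-V)}{r^2D^2}+\frac{(n-V)(n\cdot a)-Da}{rD^2},
\]
where $f$, $V$ and $a$ are evaluated at $(t-r,y,p)$. If $\supp f(t_0)\subset Q_{P_0}$, then $\|F^{in}\|_{C^1([t_0,t_1]\times U_\delta)}\le C(P_0)\,\cE_5(t_0)$.
\end{lemma}

\begin{proof}
The backward cone does not meet the wall. So we can apply Kirchhoff's formula to $\Box E=-\nabla\rho-\partial_tj$ and $\Box B=\curl j$, where $\Box=\partial_t^2-\Delta$. Let a tilde denote evaluation at time $t-r$. Since $\nabla_y(t-r)=n$, equation \eqref{general} gives
\begin{equation}\label{division}
\widetilde{\nabla_yf}=\nabla_y\tilde f-n\,\widetilde{\partial_tf},\qquad D\,\widetilde{\partial_tf}=-\dv_{y,p}(\tilde W\tilde f).
\end{equation}
The retarded sources for $E$ and $B$ are thus the $p$-integrals of
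\[
-\nabla_y\tilde f-\frac{n-V}D\dv_{y,p}(\tilde W\tilde f)\quad\text{and}\quad\curl_y(V\tilde f)+\frac{n\times V}D\dv_{y,p}(\tilde W\tilde f).
\]
We divide by $4\pi r$ and integrate by parts. There is no contribution from $r=0$, and the resulting kernels are
\[
\frac n{r^2}+W\cdot\nabla_{y,p}\frac{n-V}{rD}\qquad\text{and}\qquad-\frac{n\times V}{r^2}-W\cdot\nabla_{y,p}\frac{n\times V}{rD}.
\]
They equal $\kappa$ and $n\times\kappa$, because
\[
W\cdot\nabla n=\frac{(n\cdot V)n-V}r,\qquad W\cdot\nabla V=a,\qquad W\cdot\nabla(rD)=|V|^2-n\cdot V-r\,n\cdot a .
\]
The term $F^{in}$ consists of the free wave with data $(F,\partial_tF)(t_0)$ and of boundary terms $(t-t_0)\int_{\mathbb S^2}\int c(n,y,p)f(t_0,y,p)\,dp\,dn$, with $y=x-(t-t_0)n$ and $c$ smooth. Its bound follows from \eqref{elliptic} and Sobolev embedding.
\end{proof}

\subsection{Estimates along trajectories}
For the rest of this section we fix $T$ and $P$ and work on an interval $[0,t_*]\subset[0,T]$. The functions of $(t,z)$ denoted by $f$, $f^*$, $\varphi$, $H$ and $H_0$ are smooth and supported in $Q_P$. Constants may depend on $T$, $P$ and on bounds for the sup norms of $f$, $f^*$ and $\varphi$. They do not depend on $t_*$ or $\lambda$.

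For a function $h(t,x)$ define
\[
[h]=\sup_X\int_0^{t_*}|h(t,X(t))|\,dt,\qquad \cN(h)=[h]+\int_0^{t_*}\|h(t)\|_{H^1(\Gamma)}\,dt .
\]
The supremum is over all $C^1$ curves $X$ in $\overline U$ with $|\dot X|\le P/\sqrt{1+P^2}$, and $\Gamma=U_{4\delta}\setminus\overline{U_{3\delta}}$. For $\sigma=\pm1$ put
\[
I_\sigma h(t)=\int_0^te^{i\sigma(t-s)|\nabla|}h(s)\,ds .
\]
A \emph{symbol of order $-s$} is a function $k(\xi,p)$, smooth for $\xi\ne0$, such that $|\nabla_\xi^l\nabla_p^{l'}k|\le C_{l,l'}|\xi|^{-s-l}$ for $|p|\le P+1$ and all $l,l'$. We let $\la k,\varphi\ra$ be the function of $x$ whose Fourier transform is $\int k(\xi,p)\hat\varphi(\xi,p)\,dp$. If $s=0$, or if $k$ vanishes for $|\xi|\le1$, then Plancherel's theorem and the Cauchy-Schwarz inequality give
\begin{equation}\label{symbol}
\|\la k,\varphi\ra\|_{H^s}\lesssim\|\varphi\|_{L^2_xH^{-1}_p}\le\|\varphi\|_{L^2},\qquad \|\la k,\varphi\ra\|_{H^{s-1}}\lesssim\|\varphi\|_{H^{-1}(\R^6)} .
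\end{equation}

\begin{lemma}\label{trace}
\leavevmode
\begin{enumerate}
\item If $h$ is smooth and $\Box h=0$ on $[0,t_*]\times U_{2\delta}$, then
\[
[h]\lesssim\sup_t\big(\|h\|_{H^1(U_{2\delta})}+\|\partial_th\|_{L^2(U_{2\delta})}\big).
\]
\item For smooth functions on $\R^3$ we have
\[
\cN(e^{i\sigma t|\nabla|}h_0)\lesssim\|h_0\|_{H^1},\quad \cN(I_\sigma h)\lesssim\|h\|_{L^1_tH^1},\quad \cN(h)\lesssim\|h\|_{L^1_tH^{7/4}} .
\]
\item If $k$ has order $-1$, then $\cN(\la k,\varphi\ra)\lesssim\sup_t\|\varphi\|_{H^{-1}}^{2/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use Pallard's change of variables \cite{Pa}; its use for fields in $H^1$ is in the spirit of \cite{CI}. It suffices to treat an interval $[t_0,t_1]$ of length at most $\delta$. With $\tau=t-t_0$,
\[
h(t,X(t))=\frac1{4\pi}\int_{\mathbb S^2}(h+\tau\,\omega\cdot\nabla h+\tau\,\partial_th)(t_0,X(t)+\tau\omega)\,d\omega .
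\]
The map $(t,\omega)\mapsto X(t)+\tau\omega$ is injective for $\tau>0$ because $|\dot X|<1$. Its Jacobian is $\tau^2(1+\omega\cdot\dot X)\gtrsim\tau^2$. Hence, for any function $g$ and any $l\ge1$,
\[
\iint\tau^2|g(X(t)+\tau\omega)|^l\,d\omega\,dt\lesssim\|g\|_{L^l(U_\delta)}^l .
\]
We use $l=2$ for the two terms with derivatives. For the first term we use $l=6$, H\"older's inequality, the integrability of $\tau^{-2/5}$, and the embedding of $H^1(U_{2\delta})$ in $L^6(U_\delta)$.

(2) The first bound follows from (1), and the second follows from the first by superposition. The third follows from $H^{7/4}\subset L^\infty$.

(3) By dyadic decomposition, the inverse Fourier transform $\check k(x,p)$ of $k$ is a locally integrable function with $|\nabla_x^l\nabla_p^{l'}\check k|\lesssim|x|^{-2-l}$. Since $\Gamma$ is at a positive distance from $U$, we get $\|\la k,\varphi\ra\|_{H^1(\Gamma)}\lesssim\|\varphi\|_{H^{-1}}$. Splitting $\check k$ smoothly at $|x|=\ell\le1$, we also get
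\[
\|\la k,\varphi\ra\|_{L^\infty}\lesssim\ell\,\|\varphi\|_{L^\infty}+\ell^{-3/2}\|\varphi\|_{H^{-1}} .
\]
We take $\ell=\min\{1,\|\varphi\|_{H^{-1}}^{2/5}\}$ and recall that $\|\varphi\|_{H^{-1}}\lesssim1$.
\end{proof}

We now remove the wall. The symbol of $(E,B)\mapsto(\curl B,-\curl E)$ is a skew-Hermitian matrix with eigenvalues $0$ and $i\sigma|\xi|$, $\sigma=\pm1$. Let $k_\sigma(\xi,p)$ be the orthogonal projection of $(v,0)\in\mathbb C^6$ onto the eigenspace of $i\sigma|\xi|$. It is a symbol of order $0$, homogeneous of degree $0$ in $\xi$.

\begin{lemma}\label{wall}
Let $F$ and $F^*$ be smooth solutions of \eqref{Maxwell}--\eqref{boundary} with sources $(\rho[f],j[f])$ and $(\rho[f^*],j[f^*])$. Put $\varphi=f-f^*$ and
\begin{equation}\label{flat}
F^\flat=\big(\nabla\Delta^{-1}\rho[\varphi],0\big)-\sum_{\alpha,\sigma}e_\alpha I_\sigma\la k_\sigma,\varphi_\alpha\ra\qquad\text{on }\R^3 .
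\end{equation}
Then
\begin{align}
[F-F^*]&\lesssim\|(F-F^*)(0)\|_{(1)}+\sup_t\|\varphi\|_{H^{-1}}^{2/5}+\sum_\sigma\cN(I_\sigma\la k_\sigma,\varphi\ra),\label{wall1}\\
\|(F-F^*)(t)\|_{L^2}&\lesssim\|(F-F^*)(0)\|_{L^2}+\sup_{s\le t}\|F^\flat(s)\|_{L^2}.\label{wall2}
\end{align}
\end{lemma}

\begin{proof}
Since $\partial_t\rho[\varphi]+\dv j[\varphi]=0$, the field $F^\flat=(E^\flat,B^\flat)$ solves \eqref{Maxwell} in $\R^3$ with sources $(\rho[\varphi],j[\varphi])$. Take $\chi\in C_c^\infty(U_{4\delta})$ equal to $1$ near $\overline{U_{3\delta}}$. Then $G=F-F^*-\chi F^\flat$ lies in the domain of $M$ and
\[
\partial_tG=MG+(\nabla\chi\times B^\flat,-\nabla\chi\times E^\flat).
\]
The source is compactly supported in $\Gamma$. The group $e^{tM}$ preserves both $\|\cdot\|_{L^2}$ and $\|\cdot\|_{(1)}$. This gives \eqref{wall2}, and also
\[
\sup_t\|G\|_{(1)}\lesssim\|G(0)\|_{(1)}+\cN(F^\flat).
\]
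On $U_{3\delta}$ the field $G$ solves \eqref{Maxwell} without sources. So $[G]\lesssim\sup_t\|G\|_{(1)}$ by \eqref{elliptic} and Lemma \ref{trace}(1).

The first term of \eqref{flat} is given by a symbol of order $-1$, so Lemma \ref{trace}(3) applies to it. Finally, $F^\flat(0)$ is curl-free. Hence the proof of that lemma gives $\|\chi F^\flat(0)\|_{(1)}\lesssim\|F^\flat(0)\|_{L^\infty}\lesssim\|\varphi(0)\|_{H^{-1}}^{2/5}$. This proves \eqref{wall1}.
\end{proof}

\subsection{Estimates at high frequencies}
We use the fact that the particles are slower than light, as in \cite{KS,BGP}. Suppose that $(\partial_t+v\cdot\nabla_x)\varphi=\dv_pH+H_0$. Let $k$ be a symbol that vanishes for $|\xi|\le1$, and put
\[
k^\sharp=\frac{ik}{\sigma|\xi|+v\cdot\xi}.
\]
The order of $k^\sharp$ is one less than that of $k$. We multiply the identity
\[
\partial_s\big(e^{-i\sigma s|\xi|}\hat\varphi\big)=e^{-i\sigma s|\xi|}\big(-i(\sigma|\xi|+v\cdot\xi)\hat\varphi+\dv_p\hat H+\hat H_0\big)
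\]
by $k^\sharp$ and integrate in $s$ and $p$. This yields
\begin{equation}\label{ibp}
I_\sigma\la k,\varphi\ra=\la k^\sharp,\varphi(t)\ra-e^{i\sigma t|\nabla|}\la k^\sharp,\varphi(0)\ra+I_\sigma\big(\la\nabla_pk^\sharp,H\ra-\la k^\sharp,H_0\ra\big).
\end{equation}
To gain smallness in the presence of a large force we apply this formula twice.

\begin{lemma}\label{high}
Let $G(t,x)\in\R^6$ be smooth, with $|G|+|\nabla_{t,x}G|\le\Lambda$ on $[0,t_*]\times\overline U$, and suppose that
\[
(\partial_t+A_G)\varphi=\dv_pH+H_0 .
\]
Let $N\ge\Lambda\ge1$ and $k=(1-\Theta(\xi/N))k_\sigma$. Then
\begin{multline*}
\cN(I_\sigma\la k,\varphi\ra)\lesssim\|\varphi(0)\|_{L^2_xH^{-1}_p}\\
+\sup_t\Big(\|\varphi\|_{H^{-1}}^{2/5}+\|(H,H_0)\|_{L^2}+\Big(\frac\Lambda{N^{1/4}}+\frac{\Lambda^2}N\Big)\|\varphi\|_{L^2}\Big),
\end{multline*}
with a constant independent of $N$ and $\Lambda$.
\end{lemma}

\begin{proof}
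The symbol $k$ has order $0$ uniformly in $N$. Apply \eqref{ibp} with $H-K_G\varphi$ in place of $H$. By Lemma \ref{trace} and \eqref{symbol}, all the terms obey the stated bound, except possibly
\[
-I_\sigma\la\nabla_pk^\sharp,K_G\varphi\ra=\sum_{l=1}^6I_\sigma\la k^{(l)},G_l\varphi\ra .
\]
Here the $G_l$ are the components of $G$, and the symbols $k^{(l)}$ have order $-1$ and vanish for $|\xi|\le N$. We have
\[
(\partial_t+v\cdot\nabla_x)(G_l\varphi)=\dv_p\big(G_l(H-K_G\varphi)\big)+G_lH_0+\varphi\,(\partial_t+v\cdot\nabla_x)G_l .
\]
So we may apply \eqref{ibp} again, and the new symbols have order $-2$. By \eqref{symbol}, the two boundary terms have $H^{7/4}$ norm at most $CN^{-1/4}\Lambda\sup_t\|\varphi\|_{L^2}$. The argument of $I_\sigma$ has $H^1$ norm at most
\[
CN^{-1}\big(\Lambda^2\|\varphi\|_{L^2}+\Lambda\|(H,H_0)\|_{L^2}\big).
\]
Lemma \ref{trace}(2) completes the proof.
\end{proof}

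\subsection{Estimates at the cyclotron frequencies}
The next lemma is the central step. Its hypotheses give at once a bound of order one, and the point is to improve this to $o(1)$. The gain comes from averaging in the momentum, as in \cite{GLPS}, but along helices instead of straight lines.

\begin{lemma}\label{middle}
Fix $m\in C_c^\infty(\R^3\setminus\{0\})$ and $C_1>0$. Suppose that
\[
(\partial_t+v\cdot\nabla_x+\eps^{-1}L)\varphi=\dv_pH+H_0,\qquad\sup_t\|(\varphi,H,H_0)\|_{L^2}\le C_1\eps .
\]
Then $\cN(I_\sigma\la m(\eps\xi)k_\sigma,\varphi\ra)\to0$ as $\eps\to0$, uniformly in $t_*$, $\varphi$, $H$ and $H_0$.
\end{lemma}

\begin{proof}
Constants may depend on $m$ and $C_1$. Let $O=\{|p|<P+1\}$. We treat each component of $k_\sigma$ separately.

\emph{Step 1: an approximate inverse.} For $\zeta\ne0$ and $x\in U_\delta$, consider the operator
\[
\cT=i(\sigma|\zeta|+v\cdot\zeta)-L ,
\]
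which acts on functions of $p$. We claim that $\cT C_c^\infty(O)$ is dense in $L^2(O)$. Suppose that $g\in L^2(O)$ and $\int g\,\cT\psi\,dp=0$ for all $\psi\in C_c^\infty(O)$. Then
\[
q\beta\,\partial_\theta g=-i(\sigma|\zeta|\gamma+p\cdot\zeta)\,g
\]
in the sense of distributions. On almost every circle $\{u,|w|\text{ fixed}\}$, the function $g$ is therefore a periodic solution of this linear ordinary differential equation. A nonzero periodic solution exists only if
\[
\sigma|\zeta|\gamma+u\,b\cdot\zeta\in q\beta\,\mathbb Z .
\]
For fixed $u$ the left side is strictly monotone in $|w|$. So this condition defines a null set, and $g=0$. The claim follows.

Let $\eta>0$. For each $(\zeta,x)\in\supp m\times\supp\chi_1$, choose $\psi\in C_c^\infty(O)$ with $\|k_\sigma(\zeta,\cdot)-\cT\psi\|_{L^2(O)}<\eta$. The same $\psi$ works for nearby $(\zeta,x)$. We patch finitely many of these functions with a partition of unity in $(\zeta,x)$ and multiply by $m\chi_1$. Since $\cT$ does not differentiate in $\zeta$ or $x$, we obtain a smooth, compactly supported function $\Psi(\zeta,x,p)$, independent of $\eps$ and vanishing for $\zeta\notin\supp m$, such that
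\begin{equation}\label{approx}
m(\zeta)\chi_1(x)k_\sigma(\zeta,p)=\cT\Psi+\Psi_0,\qquad\sup_{\zeta,x}\|\Psi_0\|_{L^2(O)}\le\eta\,\|m\|_{L^\infty} .
\end{equation}

\emph{Step 2: an operator bound.} For $\Phi\in C_c^\infty(\R^3_\zeta\times\R^3_x;L^2(O))$, let $\Op(\Phi)\varphi$ be the function whose Fourier transform is
\[
\iint e^{-ix\cdot\xi}\,\Phi(\eps\xi,x,p)\varphi(x,p)\,dx\,dp=\frac1{(2\pi)^3}\iint\hat\Phi(\eps\xi,\xi',p)\hat\varphi(\xi-\xi',p)\,d\xi'\,dp .
\]
We need the standard semiclassical estimate
\begin{equation}\label{op}
\|\Op(\Phi)\varphi\|_{L^2}\le\Big(\sqrt{27}\,\sup_{\zeta,x}\|\Phi\|_{L^2(O)}+C_\Phi\,\eps^{1/2}\Big)\|\varphi\|_{L^2}.
\end{equation}
To prove it, tile $\R^3_\xi$ by cubes $J$ of side $\eps^{-1/2}$ and center $\xi_J$, and put $\hat\varphi_J=\mathbf 1_{3J}\hat\varphi$. For $\xi\in J$, replace $\eps\xi$ by $\eps\xi_J$ and $\varphi$ by $\varphi_J$. The second replacement affects only $|\xi'|\ge\eps^{-1/2}$. The $L^2(O)$ norms of $\hat\Phi$ and $\nabla_\zeta\hat\Phi$ decay rapidly in $\xi'$, uniformly in $\zeta$. So, by Young's inequality, the total error in $L^2$ is at most $C_\Phi\eps^{1/2}\|\varphi\|_{L^2}$. What remains on $J$ is the Fourier transform of $\int\Phi(\eps\xi_J,x,p)\varphi_J\,dp$. Since $\sum_J\|\varphi_J\|_{L^2}^2=27\|\varphi\|_{L^2}^2$, we obtain \eqref{op}.

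\emph{Step 3: conclusion.} We insert the equation for $\varphi$ in the definition of $\Op(\Psi)\varphi$ and integrate by parts in $x$ and $p$. For $h=\eps\Op(\Psi)\varphi$ this gives
\[
(\partial_t-i\sigma|\nabla|)h=-\Op(\cT\Psi)\varphi+h_1,
\]
where $h_1=\eps\big(\Op(v\cdot\nabla_x\Psi)\varphi-\Op(\nabla_p\Psi)H+\Op(\Psi)H_0\big)$. Since $\chi_1\varphi=\varphi$, it follows from \eqref{approx} that
\[
I_\sigma\la m(\eps\xi)k_\sigma,\varphi\ra=I_\sigma\big(\Op(\Psi_0)\varphi+h_1\big)-h(t)+e^{i\sigma t|\nabla|}h(0).
\]
All these functions have frequencies $|\xi|\lesssim1/\eps$. By \eqref{op}, both $h$ and $h_1$ have $L^2$ norm at most $C_\eta\eps^2$. Therefore
\[
\|h\|_{H^{7/4}}\le C_\eta\eps^{1/4},\qquad\|h_1\|_{H^1}\le C_\eta\eps,\qquad\|\Op(\Psi_0)\varphi\|_{H^1}\le C\eta+C_\eta\eps^{1/2},
\]
with $C$ independent of $\eta$. By Lemma \ref{trace}(2), the quantity to be estimated is at most $C\eta+C_\eta\eps^{1/4}$. We let $\eps\to0$ and then $\eta\to0$.
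\end{proof}

\section{Confinement of the plasma}\label{sec:confinement}

In this section $\lambda$ is constant, and we keep the notation $T$, $P$, $t_*$ and $[\,\cdot\,]$. We assume a priori that the solution is supported in $Q_P$, and we compare its characteristics with those of a reference solution. This assumption will be removed in Section \ref{sec:global}.

\subsection{A strong static field}

\begin{proposition}\label{strong}
Let $\lambda=1/\eps\ge1$, and let $(f^0,F^0)$ be an admissible datum satisfying \eqref{prepared}. Let $(f,F)$ be a solution of \eqref{Vlasov}--\eqref{Bext} on $[0,t_*]$ with this datum. Let $(\bar f,\bar F)$ be a guiding-center solution on $[0,T]$ with datum $(\Pi f^0,F^0)$. Suppose that $f$ and $\bar f$ are supported in $Q_P$. Then, as $\eps\to0$,
\begin{equation}\label{strong1}
\sup_{t\le t_*}\big(\|f-\bar f\|_{L^2}+\|F-\bar F\|_{L^2}\big)\lesssim\eps,\qquad[F-\bar F]=o(1).
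\end{equation}
If $Z$ and $\bar Z$ are characteristics of the two systems that start at the same point and stay in $Q_P$ on $[0,t_*]$, then
\begin{equation}\label{strong2}
\sup_{t\le t_*}|Y(Z(t))-Y(\bar Z(t))|=o(1).
\end{equation}
These bounds depend only on $T$, $P$, $C_0$, and on bounds for $\|f^0\|_{L^\infty}$, $\|\bar f\|_{C^2}$ and $\|\bar F\|_{C^2([0,T]\times U_\delta)}$.
\end{proposition}

\begin{proof}
If $\Pi g=0$, then the function
\[
L^{-1}g=\frac\gamma{2\pi q\beta}\int_0^{2\pi}\theta\,g\circ R_\theta\,d\theta
\]
is as smooth as $g$ and satisfies $LL^{-1}g=g$. We use it to build the usual first-order correctors; compare \cite{Bo2,FR}.

\emph{Step 1: the $L^2$ estimate.} Since $\Pi(\partial_t+A_{\bar F})\bar f=0$, we can define
\[
f_1=-L^{-1}(\partial_t+A_{\bar F})\bar f,\qquad\varphi=f-\bar f-\eps f_1,\qquad H_0=-\eps(\partial_t+A_{\bar F})f_1 .
\]
These functions are supported in $Q_P$. Using $L\bar f=0$, we find
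\begin{equation}\label{phi1}
(\partial_t+A_F+\eps^{-1}L)\varphi=-K_{F-\bar F}\cdot\nabla_p(\bar f+\eps f_1)+H_0 .
\end{equation}
The vector field on the left is divergence-free, and $M$ is skew-adjoint. Hence
\[
\frac d{dt}\|\varphi\|_{L^2}\lesssim\|F-\bar F\|_{L^2}+\eps,\qquad\frac d{dt}\|F-\bar F\|_{L^2}\lesssim\|\varphi\|_{L^2}+\eps .
\]
At $t=0$ we have $F=\bar F$ and $\|\varphi\|_{L^2}\lesssim\eps$. Gr\"onwall's lemma gives $\|\varphi\|_{L^2}\lesssim\eps$ and the first part of \eqref{strong1}.

\emph{Step 2: the field along trajectories.} We rewrite \eqref{phi1} as
\[
(\partial_t+A_{\bar F}+\eps^{-1}L)\varphi=\dv_pH+H_0,\qquad H=-K_{F-\bar F}\,f .
\]
Since $f$ is bounded, Step 1 gives $\|(\varphi,H,H_0)\|_{L^2}\lesssim\eps$. By Lemma \ref{trace}(2), $\cN(I_\sigma\la k_\sigma,\eps f_1\ra)\lesssim\eps$. So, in view of \eqref{wall1}, it suffices to show that $\cN(I_\sigma\la k_\sigma,\varphi\ra)\to0$.

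Let $R$ be large. We split $k_\sigma$ into three parts according to
\[
1=\Theta(R\eps\xi)+m(\eps\xi)+\big(1-\Theta(\eps\xi/R)\big),\qquad m(\zeta)=\Theta(\zeta/R)-\Theta(R\zeta).
\]
By Lemma \ref{trace}(2), the first part contributes at most
\[
C\Big(1+\frac1{R\eps}\Big)\sup_t\|\varphi\|_{L^2}\lesssim\eps+\frac1R .
\]
For fixed $R$, the second part contributes $o(1)$ by Lemma \ref{middle}, applied with $H-K_{\bar F}\varphi$ in place of $H$. For the third part we apply Lemma \ref{high} with $G=\bar F+(0,\cB/\eps)$, $\Lambda=C/\eps$ and $N=R/\eps$. Its contribution is at most $C(\eps^{1/4}+1/R)$, with $C$ independent of $R$. Letting $\eps\to0$ and then $R\to\infty$ proves \eqref{strong1}.

\emph{Step 3: the characteristics.} By \eqref{GCchar}, we have $\Pi A_{\bar F}Y=\Xi(t,Y)$, where $\Xi(t,\cdot)$ is uniformly Lipschitz on $Y(Q_P)$. The curve $Y(\bar Z)$ solves $\dot Y=\Xi(t,Y)$. Put $Y_1=-L^{-1}(A_{\bar F}Y-\Xi(t,Y))$. Since $LY=0$, along $Z$ we have
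\[
\frac d{dt}(Y+\eps Y_1)=\Xi(t,Y)+\eps(\partial_t+A_{\bar F})Y_1+K_{F-\bar F}\cdot\nabla_p(Y+\eps Y_1).
\]
The function $Y_1$ is bounded in $C^1([0,T]\times Q_P)$. Gr\"onwall's lemma therefore gives $|Y(Z)-Y(\bar Z)|\lesssim\eps+[F-\bar F]$, and \eqref{strong2} follows.
\end{proof}

\subsection{Stability of the trajectories under weak perturbations}
We now fix $\lambda$. In the next proposition the perturbation of the distribution need not be small in any $L^p$ norm.

\begin{proposition}\label{weak}
Let $(f^*,F^*)$ and $(f,F)$ be solutions of \eqref{Vlasov}--\eqref{Bext} on $[0,t_*]$ with the same constant $\lambda$, both supported in $Q_P$. Put
\[
\eta=\|(f-f^*)(0)\|_{L^2_xH^{-1}_p}+\|(F-F^*)(0)\|_{(1)} .
\]
If $Z$ and $Z^*$ are characteristics of the two solutions that start at the same point and stay in $Q_P$, then $\sup_{t\le t_*}|Z-Z^*|=o(1)$ as $\eta\to0$. This bound depends only on $T$, $P$, $\lambda$, and on bounds for $\|f\|_{L^\infty}$, $\|f^*\|_{L^\infty}$ and $\|F^*\|_{C^1([0,t_*]\times U_\delta)}$.
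\end{proposition}

\begin{proof}
Put $\varphi=f-f^*$, $G=F^*+(0,\lambda\cB)$ and $H=-K_{F-F^*}f$. Then
\[
(\partial_t+A_G)\varphi=\dv_pH,\qquad\|H\|_{L^2}\lesssim\|F-F^*\|_{L^2}.
\]
We write this equation in divergence form, cut off the vector field $A_G$ outside a neighborhood of $Q_P$, and test against solutions of the dual transport equation. The vector field is Lipschitz, so the $H^1$ norm of such a solution changes by a bounded factor. This gives
\begin{equation}\label{weak1}
\|\varphi(t)\|_{H^{-1}}\lesssim\eta+\int_0^t\|F-F^*\|_{L^2}\,ds .
\end{equation}

Next we estimate \eqref{flat} in $L^2$. The function $\rho[\varphi]$ is supported in a fixed compact set, so its Fourier transform is bounded by $C\|\varphi\|_{H^{-1}}$ for $|\xi|\le1$. Since $|\xi|^{-1}$ is square integrable there, $\|\nabla\Delta^{-1}\rho[\varphi]\|_{L^2}\lesssim\|\varphi\|_{H^{-1}}$. For the symbol $\Theta k_\sigma$ we use the second bound in \eqref{symbol} directly. For $(1-\Theta)k_\sigma$ we first apply \eqref{ibp}, with $H-K_G\varphi$ in place of $H$, and then use the same bound. Since $\|K_G\varphi\|_{H^{-1}}\lesssim\|\varphi\|_{H^{-1}}$, inequality \eqref{wall2} gives
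\[
\|(F-F^*)(t)\|_{L^2}\lesssim\eta+\sup_{s\le t}\|\varphi(s)\|_{H^{-1}}+\int_0^t\|F-F^*\|_{L^2}\,ds .
\]
With \eqref{weak1} and Gr\"onwall's lemma we conclude that $\|\varphi\|_{H^{-1}}+\|F-F^*\|_{L^2}\lesssim\eta$.

Now let $N$ be large. By \eqref{symbol}, $\|\la\Theta(\xi/N)k_\sigma,\varphi\ra\|_{H^1}\lesssim N^2\eta$. For the remaining frequencies we apply Lemma \ref{high}, in which $\Lambda$ is now fixed and $\|\varphi\|_{L^2}\lesssim1$. By \eqref{wall1},
\[
[F-F^*]\lesssim N^2\eta+\eta^{2/5}+N^{-1/4}.
\]
Thus $[F-F^*]\to0$ as $\eta\to0$. Finally, Gr\"onwall's lemma for the characteristic equations gives $|Z-Z^*|\lesssim[F-F^*]$.
\end{proof}

\section{Bounds for the momentum support of the guiding-center system}\label{sec:momentum}

In this section we drop the bars. Conservation of $\mu$ bounds the two components of $p$ perpendicular to $b(x)$. This resembles the criterion of Luk-Strain \cite{LS}, who showed for the Vlasov-Maxwell system that it suffices to bound the projection of the momentum support on a fixed plane. Here the plane varies with $x$, and we argue directly.

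\begin{proposition}\label{momentum}
Let $(f,F)$ be a guiding-center solution on $[t_0,t_1]$, with $t_1\le t_0+\delta$ and $\supp f(t_0)\subset Q_{P_0}$. Then $f$ is supported in $Q_P$, where $P$ depends only on $P_0$ and on a bound for $\cE_5(t_0)$.
\end{proposition}

\begin{proof}
Constants may depend on $P_0$ and $\cE_5(t_0)$. Put $\la u\ra=\sqrt{1+u^2}$ and
\[
e(t)=\sup_{\overline U}|E(t)|,\qquad P(t)=2+P_0+\max_\alpha|q_\alpha|\int_{t_0}^te(s)\,ds .
\]
By \eqref{GCchar}, we have $\gamma\le P(t)$ on the support of $f(t)$. Since $\mu$ is conserved and $\beta$ is bounded above and below, we also have $|w|\lesssim1$ there. Thus $\gamma$ is comparable to $\la u\ra$, and $1-|V|^2\lesssim\la u\ra^{-2}$.

By \eqref{GCchar} again, $a=a_\parallel b+a_\perp$, where
\[
a_\parallel=q\,\frac{1+|w|^2}{\gamma^3}\,E\cdot b+\frac{|w|^2}{2\gamma^2}\dv b,\qquad a_\perp=\frac{u^2}{\gamma^2}\,(b\cdot\nabla)b .
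\]
The vector $a_\perp$ is bounded and orthogonal to $V$, so $|n\cdot a_\perp|\lesssim|n-V|$. Also $|n-V|^2\le2D\le4$. Hence the kernel in \eqref{rep} satisfies
\begin{equation}\label{kernelbound}
r^2|\kappa|\lesssim\big(\la u\ra^{-2}+\la u\ra^{-3}e(t-r)\big)D^{-3/2}+D^{-1}.
\end{equation}

Fix $x\in\overline U$, $r\le\delta$ and $u\ne0$, and put $\Phi(n)=n-\operatorname{sign}(u)\,b(x-rn)$. Then $D=1-|V|+\frac12|V||\Phi(n)|^2$. Since $|\Phi|\le2$, this implies
\[
D\ge\max\big\{1-|V|,\tfrac14|\Phi(n)|^2\big\}\gtrsim\la u\ra^{-2}+|\Phi(n)|^2 .
\]
By \eqref{delta}, $|\Phi(n)-\Phi(n')|\ge\frac12|n-n'|$. So the set $\{n\in\mathbb S^2:|\Phi(n)|\le s\}$ has diameter at most $4s$ and area $O(s^2)$. It follows that
\[
\int_{\mathbb S^2}\frac{dn}{(\la u\ra^{-2}+|\Phi|^2)^{3/2}}\lesssim\la u\ra,\qquad\int_{\mathbb S^2}\frac{dn}{\la u\ra^{-2}+|\Phi|^2}\lesssim\log(2\la u\ra).
\]

We insert the lower bound for $D$ in \eqref{kernelbound}. In \eqref{rep} we bound $f$ by its supremum and integrate first in $w$, then in $n$, and then in $u$. This gives
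\begin{align*}
e(t)&\lesssim1+\int_{t_0}^t\int_{|u|\le P(s)}\Big(\frac1{\la u\ra}+\frac{e(s)}{\la u\ra^2}+\log(2\la u\ra)\Big)\,du\,ds\\
&\lesssim1+\int_{t_0}^t\big(e(s)+P(s)\log P(s)\big)\,ds .
\end{align*}
Thus $y=e+P$ satisfies $y(t)\le C+C\int_{t_0}^ty\log y\,ds$. By the logarithmic Gr\"onwall lemma, $y$ is bounded on $[t_0,t_1]$ in terms of $C$.
\end{proof}

\section{Estimates for the derivatives}\label{sec:derivatives}

We adapt the continuation argument of Glassey-Strauss \cite{GS} to \eqref{general} and to the presence of the wall. Here $(f,F)$ solves either system. For \eqref{Vlasov} the amplitude $\lambda$ may depend on $t$. For the guiding-center system, $\lambda$ is to be replaced by $0$ in the bounds.

\subsection{First derivatives}

\begin{lemma}\label{first}
Let $(f,F)$ be a solution on $[t_0,t_1]$, $t_1\le t_0+\delta$, supported in $Q_P$. Then $\|F\|_{C^1([t_0,t_1]\times U_\delta)}$ and $\|f\|_{C^1}$ are bounded in terms of $P$, $\cE_5(t_0)$ and $\|\lambda\|_{C^1([t_0,t_1])}$.
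\end{lemma}

\begin{proof}
Now $D$ is bounded below. Each integral in \eqref{rep} has the form
\begin{equation}\label{polar}
\int_0^{t-t_0}\!\!\int_{\mathbb S^2}\int\big((c_0+rc_1a)f\big)(t-r,x-rn,p)\,dp\,dn\,dr,
\end{equation}
with $c_0$ and $c_1$ smooth functions of $(n,y,p)$. Since $|a|\lesssim1+|F|$, Gr\"onwall's lemma shows that $F$ is bounded on $U_\delta$. Put
\[
g(t)=\|\nabla_{t,x}F(t)\|_{L^\infty(U_\delta)},\qquad h(t)=2+\sup_{t_0\le s\le t}\|\nabla_{t,z}f(s)\|_{L^\infty} .
\]
Differentiating the transport equation and integrating along characteristics, we get
\begin{equation}\label{logh}
\log h(t)\lesssim1+\int_{t_0}^tg(s)\,ds .
\end{equation}

We differentiate \eqref{polar} in $t$ or $x$. The terms in which the derivative does not fall on $f$ are bounded by $C+C\int_{t_0}^tg$. We split the remaining term with the cutoff $\Theta((x-y)/\ell)$, where $\ell=1/h(t)$. The inner part is bounded by $C\ell h(t)=C$.

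In the outer part we write $dn\,dr=r^{-2}dy$, express the derivative of $f$ by \eqref{division}, and integrate by parts in $(y,p)$. The boundary term on $r=t-t_0$ is bounded. The new integrand is supported in $r\ge\ell$ and is bounded by $Cr^{-3}+Cr^{-1}g(t-r)$, where the second term comes from differentiating $\tilde a$. Altogether,
\[
g(t)\lesssim1+\log h(t)+\int_{t_0}^tg(s)\,ds .
\]
By \eqref{logh} and Gr\"onwall's lemma, $g$ and $h$ are bounded.
\end{proof}

\subsection{Higher derivatives}

\begin{proposition}\label{higher}
Let $(f,F)$ be a solution on $[0,t_*]\subset[0,T]$, supported in $Q_P$, and let $k\ge5$. Then
\begin{equation}\label{energy}
\frac d{dt}\cE_k\le C(k,P)\big(1+\lambda(t)+\|F\|_{W^{1,\infty}(U_\delta)}+\|f\|_{W^{1,\infty}}\big)\cE_k .
\end{equation}
Moreover, $\sup_{t\le t_*}\cE_k$ is bounded in terms of $k$, $T$, $P$, $\cE_k(0)$ and $\|\lambda\|_{C^1([0,T])}$.
\end{proposition}

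\begin{proof}
Since $j$ has compact support in $\Omega$, we have
\[
\frac d{dt}\|M^iF\|_{L^2}\le\|M^i(j,0)\|_{L^2}\lesssim\|f\|_{H^i} .
\]
In the transport equation we may replace $F$ by $\chi_1F$ and cut off the coefficients outside a neighborhood of $Q_P$. By \eqref{elliptic} and Gauss's law, $\|\chi_1F\|_{H^k}\lesssim\cE_k$. We apply a derivative $\partial^l$ of order at most $k$ and use $\dv_zW=0$. For the part of $W$ that is independent of $F$, Leibniz's rule bounds the commutator by $C(1+\lambda)\|f\|_{H^k}$. For the part $W_1$ that is linear in $\chi_1F$ we use the Moser inequality
\[
\|[\partial^l,W_1\cdot\nabla]f\|_{L^2}\lesssim\|\nabla W_1\|_{L^\infty}\|f\|_{H^k}+\|W_1\|_{H^k}\|\nabla f\|_{L^\infty} .
\]
This proves \eqref{energy}. The last assertion follows by applying Lemma \ref{first} and \eqref{energy} on consecutive intervals of length $\delta$.
\end{proof}

\section{Global wellposedness: Proofs of the main theorems}\label{sec:global}

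\subsection{Local solutions and their continuation}
The following facts hold for both systems.

\smallskip
\noindent\textbf{(Existence)} Let an admissible datum be given, and put $F^{(0)}=F^0$. Given $F^{(n)}$, let $f^{(n+1)}$ solve the linear equation \eqref{general} with the field $F^{(n)}$. Then define $F^{(n+1)}$ by Duhamel's formula for $e^{tM}$, with the current of $f^{(n+1)}$. The continuity equation propagates Gauss's law, so \eqref{elliptic} applies to each iterate.

The two Lipschitz norms in \eqref{energy} are bounded by $C\cE_5$. Hence the proof of \eqref{energy} bounds $\cE_5$ for all the iterates, and their supports stay in a fixed compact subset of $U\times\R^3$, on a time interval that depends only on $\cE_5(0)$, on a bound for $\lambda$, and on a compact set containing $\supp f^0$. The estimate for $\cE_k$ is linear in the top norm, so all the $\cE_k$ are bounded on the same interval. The $L^2$ estimate below shows that the iterates converge in $L^2$, and by interpolation they converge in all these norms.

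The condition $B\cdot\nu=0$ persists because $E\times\nu=0$. The fields are smooth up to the wall, because a field in $L^2(\Omega)$ with divergence and curl in $H^{k-1}(\Omega)$, and with vanishing tangential or normal trace, belongs to $H^k(\Omega)$ \cite{ABDG}.

\smallskip
\noindent\textbf{(Uniqueness)} For two solutions with supports in $Q_P$ we have
\[
\frac d{dt}\|f-f^*\|_{L^2}\lesssim\|\nabla_zf^*\|_{L^\infty}\|F-F^*\|_{L^2},\qquad\frac d{dt}\|F-F^*\|_{L^2}\lesssim\|f-f^*\|_{L^2} .
\]
So solutions with the same datum coincide.

\smallskip
\noindent\textbf{(Non-negativity)} The function $f$ is constant along characteristics, so $f\ge0$.

\smallskip
\noindent\textbf{(Continuation)} By Proposition \ref{higher} and local existence, a solution on $[0,T')$, $T'<\infty$, extends beyond $T'$ if its support stays in a compact subset of $U\times\R^3$. A continuity argument then gives the following principle.

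\begin{quote}
$(\ast)$ Let $S_0\subset S$ be compact subsets of $U\times\{|p|<P\}$, with $\supp f^0\subset S_0$. Suppose that, whenever the solution exists on $[0,t_*]\subset[0,T]$ and all characteristics from $S_0$ stay in $Q_P$ on $[0,t_*]$, they in fact stay in $S$. Then the solution exists on $[0,T]$, and these characteristics stay in $S$.
\end{quote}

\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}
Let $S_0\subset U\times\R^3$ be any compact set that contains the supports of $f^0$ and $\Pi f^0$ for all data in $\cD$. By \eqref{GCchar}, a guiding center moves along a field line with speed less than $1$. So, up to time $T$, guiding centers issued from $S_0$ remain in the set swept out by the $x$-projection of $S_0$ under the flow of $b$ during the times $[-T,T]$. By Hypothesis \ref{hyp}, this is a compact subset of $U$.

We apply Propositions \ref{momentum} and \ref{higher} alternately on intervals of length $\delta$. They show that the guiding-center solution with datum $(\Pi f^0,F^0)$ exists on $[0,T]$, with all the $\cE_k$ bounded uniformly over $\cD$. The equations then bound its time derivatives as well. Since $T$ is arbitrary, this proves Theorem \ref{thm3}(1).

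In particular $\bar E$ is uniformly bounded on $[0,T]\times\overline U$. So there are $P$ and a compact set $S_1\subset U\times\{|p|<P\}$ that contains all guiding-center characteristics from $S_0$ up to time $T$. Since $x$ and $\gamma$ are components of $Y$, for small $\eta_1>0$ the set
\[
S=\{z\in Q_P:\dist(Y(z),Y(S_1))\le\eta_1\}
\]
is a compact subset of $U\times\{|p|<P\}$. By \eqref{strong2}, there is $\lambda_0$ such that the hypothesis of $(\ast)$ holds for all $\lambda\ge\lambda_0$ and all data in $\cD$ satisfying \eqref{prepared}. This proves Theorem \ref{thm2}. It also shows that \emph{all} characteristics from $S_0$ stay in $S$, which we use below.

Proposition \ref{strong} now applies with $t_*=T$. Since $\mu$ is a smooth function of $Y$, it gives Theorem \ref{thm3}(2). \qed

\subsection{Construction of the time-dependent field: Proof of Theorem \ref{thm1}}
We construct $\lambda(t)$ by repeating the following step, which consists of one pulse followed by a static field.

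\begin{lemma}\label{step}
Let $\cD$ be a bounded family, and let $\lambda_-$, $T$ and $\tau_0$ be positive. There are $\tau\in(0,\tau_0)$ and a smooth positive function $\lambda$ on $[0,\tau+T]$, equal to $\lambda_-$ near $0$ and constant on $[\tau,\tau+T]$, such that every datum in $\cD$ has a solution on $[0,\tau+T]$. The values of these solutions at time $\tau+T$ form a bounded family.
\end{lemma}

\begin{proof}
\emph{Step 1: the static field.} Let $S'\subset U\times\R^3$ be a compact set containing all the initial supports. For small $\eta_0>0$, the set
\[
S_0=\{z\in\overline U\times\R^3:\dist(Y(z),Y(S'))\le\eta_0\}
\]
is a compact, rotation-invariant subset of $U\times\R^3$. The data $(\Pi f^0,F^0)$ form a bounded family of gyrotropic data. By the proof of Theorem \ref{thm2}, there is a constant $\lambda_+$ for which they have solutions $(f^*,F^*)$ on $[0,T]$, and all characteristics from $S_0$ stay in a fixed compact subset of some $U\times\{|p|<P\}$. We now fix $\lambda_+$. By Proposition \ref{higher}, the fields $F^*$ are uniformly bounded in $C^1([0,T]\times U_\delta)$.

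Proposition \ref{weak} and $(\ast)$ then give $\eta>0$ with the following property. Suppose that $(f^0,F^0)\in\cD$ and that $(f^1,F^1)$ is an admissible datum with
\begin{equation}\label{target}
\begin{gathered}
\supp f^1\subset S_0,\qquad\|f^1\|_{L^\infty}\le\|f^0\|_{L^\infty},\\
\|f^1-\Pi f^0\|_{L^2_xH^{-1}_p}+\|F^1-F^0\|_{(1)}\le\eta .
\end{gathered}
\end{equation}
Then $(f^1,F^1)$ has a solution on $[0,T]$ with $\lambda=\lambda_+$, supported in a fixed compact subset of $U\times\R^3$. It remains to reach \eqref{target} by a pulse.

\emph{Step 2: mixing of the gyrophase.} For $s\in\R$, let $e^{-sL}g=g\circ R_{-sq\beta/\gamma}$. We claim that, for $g\in L^2(S_0)$,
\begin{equation}\label{mixing}
\|e^{-sL}g-\Pi g\|_{L^2_xH^{-1}_p}\to0\qquad\text{as }s\to\infty .
\end{equation}
The operators $e^{-sL}-\Pi$ are uniformly bounded on $L^2$ and vanish on gyrotropic functions. So it suffices to treat a single harmonic, $g\circ R_\theta=e^{il\theta}g$ with $l\neq0$. Then $e^{-sL}g=e^{-ilsq\beta/\gamma}g$. For almost every $x$, this tends to zero weakly in $L^2_p$, by the Riemann-Lebesgue lemma in the variable $1/\gamma$. As the support is compact, it tends to zero strongly in $H^{-1}_p$. Dominated convergence in $x$ proves \eqref{mixing}.

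The convergence is uniform on precompact subsets of $L^2$. We can therefore fix $s>0$ such that $\|e^{-sL}f^0-\Pi f^0\|_{L^2_xH^{-1}_p}\le\eta/2$ for all data in $\cD$.

\emph{Step 3: the pulse.} For small $\tau$, choose a smooth positive function $\lambda$ on $[0,\tau]$ that equals $\lambda_-$ near $0$, equals $\lambda_+$ near $\tau$, and satisfies $\int_0^\tau\lambda\,dt=s$. As long as the solution is supported in $S_0$, inequality \eqref{energy} gives
\[
\frac d{dt}\cE_5\le C(1+\lambda(t)+\cE_5)\cE_5 .
\]
If $\tau$ is small enough, it follows that $\cE_5\le C_s$, where $C_s$ denotes constants that depend on $s$ and $\cD$ but not on $\tau$. Since $LY=0$, along a characteristic we have $|\frac d{dt}Y|=|A_FY|\le C_s$. Thus, for small $\tau$, the value of $Y$ changes by less than $\eta_0/2$. By continuation, the solution exists on $[0,\tau]$ and is supported in $S_0$.

Finally, $\partial_tF=MF-(j,0)$ and $(\partial_t+\lambda(t)L)f=-A_Ff$. Hence
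\[
\|F(\tau)-F^0\|_{(1)}+\|f(\tau)-e^{-sL}f^0\|_{L^2}\le C_s\tau .
\]
For small $\tau$, the datum $(f(\tau),F(\tau))$ therefore satisfies \eqref{target}. We set $\lambda=\lambda_+$ on $[\tau,\tau+T]$. By Step 1, the solutions exist on $[0,\tau+T]$ and are supported in a fixed compact subset of $U\times\R^3$. By Proposition \ref{higher}, their final values form a bounded family.
\end{proof}

To prove Theorem \ref{thm1}, fix $T>0$ and a sequence $\tau_n>0$ with arbitrarily small sum. Apply Lemma \ref{step} to $\cD$, with $\lambda_-=1$ and a pulse shorter than $\tau_1$. At step $n$, apply it to the family of final values from step $n-1$, with $\lambda_-$ equal to the last value of $\lambda$ and a pulse shorter than $\tau_n$. Each step lasts longer than $T$. The pieces therefore join into a smooth function $\lambda$ on $[0,\infty)$ and into global solutions whose spatial support stays in $U$. Uniqueness was shown above. \qed

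\end{document}
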